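\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,geometry,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title[Infinitely many nonlocal free boundary minimal surfaces]{Infinitely many nonlocal free boundary minimal surfaces and their regularity across the boundary}
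\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all $n\ge2$ and all $s\in(0,1)$, every smooth bounded domain of $\R^n$ carries infinitely many free boundary $s$-minimal hypersurfaces that do not stick to its boundary. Outside a closed set of vanishing $\mathscr H^{n-2-s}$ measure (a finite set if $n=2$), they are smooth in the domain, of class $C^{1,\gamma}$ across its boundary, and orthogonal to it. The proof uses no monotonicity formula. Its main ingredients are an improvement of flatness at the boundary and a Bernstein theorem in the half-plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Free boundary minimal surfaces, local and nonlocal}

A soap film whose rim can slide along the wall of a vessel is at rest when its mean curvature vanishes and it hits the wall at a right angle. Such equilibria are usually unstable, and are found by min-max methods, see~\cite{LZ21}. Wang~\cite{Wan24} proved that there are infinitely many of them in every compact manifold with boundary of dimension between $3$ and $7$. This is the free boundary version of Yau's conjecture, settled for closed manifolds by Song~\cite{Son23}.

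Here we treat the same problem for the fractional perimeter of Caffarelli, Roquejoffre and Savin~\cite{CRS10}. Fix $n\ge2$ and $s\in(0,1)$. Given an open set $\Omega\subset\R^n$ and a measurable set $E\subset\R^n$, we write
\[
K(z)\coloneqq|z|^{-n-s},\qquad u\coloneqq\chi_E-\chi_{E^c},\qquad Q\coloneqq\R^{2n}\setminus(\Omega^c\times\Omega^c),
\]
and, omitting the normalising constant,
\[
\Per_s(E;\Omega)\coloneqq\frac14\iint_Q\big(1-u(x)u(y)\big)K(x-y)\,dx\,dy.
\]
Inclusions involving $E$ hold up to null sets. We denote by $\overline E$ the support of $\chi_E\,dx$, and put $\partial E\coloneqq\overline E\cap\overline{E^c}$.

Call a field $X\in C_c^\infty(\R^n,\R^n)$ \emph{tangent} if it is tangent to $\partial\Omega$ along $\partial\Omega$. Badran, Dipierro and Valdinoci~\cite{BDV25} call $\partial E$ a \emph{free boundary $s$-minimal hypersurface} if $E$ is critical for $\Per_s(\cdot\,;\Omega)$ along the flows of all tangent fields. They derive the equations
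\begin{align}
\pv\int_{\R^n}u(y)K(x-y)\,dy&=0\qquad\text{for }x\in\partial E\cap\Omega,\label{EL1}\\
w(x)\coloneqq\int_\Omega u(y)K(x-y)\,dy&=0\qquad\text{for }x\in\partial E\setminus\overline\Omega.\label{EL2}
\end{align}

Two basic questions remain after their work. The first is existence in a general domain: the examples in~\cite{BDV25} either rely on special geometry or are degenerate, like $E=\Omega$. The second is regularity. Orthogonality is proved in~\cite{BDV25} for surfaces already known to be transversal and of class $C^{1,\alpha}$, with $\alpha>s$, on both sides of $\partial\Omega$. On the other hand, it is shown there that general critical points can stick to $\partial\Omega$ and obey no uniform density estimate.

\subsection{Existence of infinitely many solutions}

Our main result addresses both questions, for every $s$ and with no convexity or genericity assumption. By Morse index we mean the largest dimension of a space of tangent fields on which the second variation is negative definite.

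\begin{theorem}\label{thm:main}
Let $n\ge2$, $s\in(0,1)$ and let $\Omega\subset\R^n$ be a bounded domain of class $C^\infty$. There exist $C=C(\Omega,s)$ and $\gamma=\gamma(n,s)>0$ such that, for every integer $\p\ge1$, there is a free boundary $s$-minimal hypersurface $\partial E$ in $\Omega$ with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item Its Morse index is at most $\p$, and $C^{-1}\p^{s/n}\le\Per_s(E;\Omega)\le C\p^{s/n}$.
\item Outside $\Omega$ we have $E=\{w>0\}$. Both $E\cap\Omega$ and $E^c\cap\Omega$ have positive lower density at every point of $\partial E\cap\overline\Omega$.
\item There is a closed set $S\subset\partial E\cap\overline\Omega$, with
\[
\mathscr H^{n-2-s}(S)=0\quad\text{if }n\ge3,\qquad \#S\le\p\quad\text{if }n=2,
\]
such that, in a full neighbourhood of each point of $(\partial E\cap\overline\Omega)\setminus S$, the set $\partial E$ is a hypersurface of class $C^{1,\gamma}$, smooth off $\partial\Omega$, and orthogonal to $\partial\Omega$ wherever they meet.
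\end{enumerate}
In particular, there are infinitely many such hypersurfaces.
\end{theorem}

The closest earlier result is the nonlocal Yau conjecture in closed manifolds, proved by Caselli, Florit-Simon and Serra~\cite{CFS23}. We follow their way of turning an index bound into interior estimates, which builds on~\cite{SV13,CSV19}. The new part of Theorem~\ref{thm:main} is the analysis at $\partial\Omega$. There the Caffarelli--Silvestre extension does not localise the energy, and we know of no monotonicity formula, so blow-ups are not known to be cones.

A contact line has dimension $n-2$, so $S$ is negligible in it. We do not know whether the exponent $n-2-s$ is optimal; see Remark~\ref{rem:3} for an improvement inside $\Omega$. Nor do we claim that each of our hypersurfaces reaches $\partial\Omega$: solutions that avoid it exist, by~\cite{BDV25}.

Theorem~\ref{thm:main} will be proved in Sections~\ref{sec:minmax} and~\ref{sec:sing}, by means of the three results that we state next.

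\subsection{Absence of stickiness}

We say that an open set $\Omega$ is \emph{$R$-regular} if $\partial\Omega$ is smooth and admits interior and exterior tangent balls of radius $R$ at each point. This includes half-spaces and $\R^n$. We write $d\coloneqq\operatorname{dist}(\cdot,\partial\Omega)$.

\begin{definition}\label{def:N}
A free boundary $s$-minimal set $E$ is a \emph{Neumann solution} in $\Omega$, with constant $M$, if the following hold.
\begin{enumerate}[label=\rm(N\arabic*)]
\item If $B_{2r}(x)\subset\Omega$, the classical perimeter of $E$ in $B_r(x)$ is at most $Mr^{n-1}$. If moreover $x\in\partial E$, then $E\cap B_r(x)$ and $E^c\cap B_r(x)$ have measure at least $r^n/M$.
\item If $x\in\partial E\cap\Omega$ lies on the boundary of a ball contained in $E^c$ (respectively, in $E$), then the integral in~\eqref{EL1} is nonnegative (respectively, nonpositive).
\item $uw\ge0$ almost everywhere outside $\Omega$.
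\end{enumerate}
\end{definition}

Condition (N3) says that $E\setminus\Omega$ has least energy once $E\cap\Omega$ is given. Although (N1) concerns only interior balls, it propagates to the boundary.

\begin{theorem}\label{thm:stick}
Let $E$ be a Neumann solution in an $R$-regular set $\Omega$ and let $x_0\in\partial E\cap\partial\Omega$. Then
\[
\min\big\{|E\cap\Omega\cap B_r(x_0)|,\ |E^c\cap\Omega\cap B_r(x_0)|\big\}\ge cr^n\qquad\text{for all }r\le cR,
\]
where $c=c(n,s,M)>0$. In particular, $E$ does not stick to $\Omega$ at $x_0$.
\end{theorem}

We will prove Theorem~\ref{thm:stick} in Section~\ref{sec:stick}.

\subsection{Flatness and regularity across the boundary}

The next result is a boundary counterpart of the flatness theorem in~\cite{CRS10}.

\begin{theorem}\label{thm:flat}
There exist $\gamma=\gamma(n,s)>0$ and $\eps_0=\eps_0(n,s,M)>0$ with the following property. Let $E$ be a Neumann solution in a $1/\eps_0$-regular set $\Omega$, let $0\in\partial\Omega$ with inner normal $e_n$, and assume that
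\[
\big|(E\triangle\{x_1<0\})\cap\Omega\cap B_{1/\eps_0}\big|\le\eps_0.
\]
Then $\partial E\cap B_1$ is a graph of class $C^{1,\gamma}$ in the direction $e_1$, smooth off $\partial\Omega$, which meets $\partial\Omega$ orthogonally.
\end{theorem}

The proof, contained in Section~\ref{sec:flat}, linearises the problem to the nonlocal Neumann problem of~\cite{DRV17}, whose regularity was studied in~\cite{AFR23,DRVW25}.

\subsection{A Bernstein theorem in the half-plane}

At most boundary points, stability will reduce the blow-ups to planar Lipschitz graphs. These are classified by the following result.

\begin{theorem}\label{thm:bern}
Let $n=2$ and $\Omega=\{x_2>0\}$. Let $f\colon\R\to\R$ be continuous, and of class $C^2$ in $(0,\infty)$ with $\sup_{y>0}(|f'(y)|+y|f''(y)|)<\infty$. If $E=\{x_1<f(x_2)\}$ satisfies~\eqref{EL1} and~\eqref{EL2}, then $f$ is constant.
\end{theorem}

The difficulty is to exclude graphs that oscillate in $\log y$. The linearised problem does have solutions $y^a\cos(b\log y)$, with $a$ close to $1.19$ for small $s$, see~\cite{DRVW25}, so there is little room above linear growth. We insert a flat layer between the graph and the wall, and show that this does not increase a suitably renormalised energy. The key is a nonlinear boundary inequality, Lemma~\ref{lem:key}, which comes from a \emph{local} differential inequality for the potential $w$. Theorem~\ref{thm:bern} will be established in Section~\ref{sec:bern}.

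\section{Compactness and proof of Theorem~\ref{thm:stick}}\label{sec:stick}

Let $\Phi_\tau$ be the flow of a tangent field $X$, with Jacobian $J_\tau$. For $j\in\{1,2\}$, the $j$-th variation is
\begin{equation}\label{var}
\delta^j_E[X]\coloneqq\frac14\iint_Q\big(1-u(x)u(y)\big)\,\partial_\tau^j\big|_{\tau=0}\Big(K\big(\Phi_\tau(x)-\Phi_\tau(y)\big)J_\tau(x)J_\tau(y)\Big)\,dx\,dy.
\end{equation}
The last factor is at most $C_XK(x-y)$ in absolute value, and vanishes unless $x$ or $y$ lies in $\operatorname{spt}X$. We use~\eqref{var} to define criticality when $\Omega$ is unbounded. In this section, constants depend only on $n$, $s$ and $M$.

\begin{lemma}\label{lem:energy}
Let $\Omega$ be $R$-regular, let $E$ satisfy {\rm(N1)}, let $B$ be a ball of radius $r\le R$, and let $\rho\le r$. Then
\[
\iint_{Q\cap\{x\in B,\ |x-y|<\rho\}}\big(1-u(x)u(y)\big)K(x-y)\,dx\,dy\le Cr^{n-1}\rho^{1-s}\log\frac{2r}\rho.
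\]
Without the restriction $|x-y|<\rho$, the integral is at most $Cr^{n-s}$.
\end{lemma}

\begin{proof}
The pairs with $|x-y|>d(x)/10$ contribute at most $C\int_{B\cap\{d<10\rho\}}d^{-s}\le Cr^{n-1}\rho^{1-s}$. For the others, cover $B\cap\Omega$ by Whitney balls, with radii comparable to $\min\{d,r\}$. By (N1), a ball of radius $t$ contributes at most $Ct^{n-1}\min\{t,\rho\}^{1-s}$, and at most $C(r/t)^{n-1}$ balls have radius in $[t,2t]$. Summing gives the first claim. The second follows by taking $\rho=r$.
\end{proof}

The next fact goes back to M.~Riesz.

\begin{lemma}\label{lem:ucp}
For any measurable $E$, we have $w\ne0$ almost everywhere outside $\overline\Omega$.
\end{lemma}

\begin{proof}
Otherwise, by analyticity, all derivatives of $w$ vanish at some point outside $\overline\Omega$, say the origin. Taking Laplacians shows that the span of the derivatives of $K$ contains $|y|^{-2j}K(y)$ for all $j\ge0$. By induction on $|\beta|$, it contains $y^\beta|y|^{-2|\beta|-2j}K(y)$. Hence $\int_\Omega u(y)P(y/|y|^2)K(y)\,dy=0$ for all polynomials $P$. By Weierstrass' theorem $u=0$ in $\Omega$, which is absurd.
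\end{proof}

\begin{lemma}\label{lem:comp}
Let $E_k$ be Neumann solutions with constant $M$ in $R_k$-regular sets $\Omega_k$, with $0\in\overline{\Omega_k}$ and $R_k\to\infty$. Along a subsequence, $\Omega_k$ converges to a set $\Omega$ which is a half-space or $\R^n$, and $E_k$ converges in $L^1_{\rm loc}(\R^n)$ to a Neumann solution $E$ in $\Omega$ with constant $M$. Moreover, $\overline{E_k}\to\overline E$ and $\overline{E_k^c}\to\overline{E^c}$ locally in $\Omega$ in the Hausdorff sense.
\end{lemma}

\begin{proof}
The convergence in $\Omega$, and (N1) for $E$, follow from (N1) for $E_k$. Then $w_k\to w$ outside $\overline\Omega$, and Lemma~\ref{lem:ucp} gives the convergence there, as well as (N3). Criticality passes to the limit by Lemma~\ref{lem:energy}, since each field tangent to $\partial\Omega$ is a $C^1$ limit of fields tangent to $\partial\Omega_k$.

If $B_R(y)\subset E^c$ and $x\in\partial B_R(y)$, comparison with the tangent half-space gives
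\begin{equation}\label{ball}
\int_{\rho'<|z|<\rho}u(x+z)K(z)\,dz\le C\rho^{1-s}/R\qquad\text{for }0<\rho'<\rho\le R.
\end{equation}
So (N2) at $x$ is equivalent to
\begin{equation}\label{visc}
\int_{|z|>\rho}u(x+z)K(z)\,dz\ge-C\rho^{1-s}/R\qquad\text{for all }\rho\in(0,R).
\end{equation}
Shrink the ball so that its closure lies in $\Omega$ and meets $\overline E$ only at $x$. The points of $\overline{E_k}$ closest to its centre converge to $x$, and~\eqref{visc} passes to the limit.
\end{proof}

\begin{lemma}\label{lem:wedge}
Let $E$ be a Neumann solution in $\Omega=\{x_n>0\}$. Suppose that $E\cap\Omega$ lies either in a slab $\{x_n\le b\}$, or in a half-space $\{a\cdot x\le0\}$ with $a_n>0$. Then $E\cap\Omega$ is empty.
\end{lemma}

\begin{proof}
Suppose not. In the first case take $b$ minimal. By horizontal translations and Lemma~\ref{lem:comp}, we may assume that $be_n\in\overline E$. Then (N2) forces $E=\{x_n<b\}$. But then $w(-te_n)=c(t^{-s}-2(t+b)^{-s})<0$ for large $t$, against (N3).

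In the second case, after a rotation, $E\cap\Omega\subset\{x_1+\theta x_n\le0\}$ with $\theta>0$ maximal. We use dilations, translations in $x_2,\dots,x_{n-1}$ and Lemma~\ref{lem:comp} to reduce to the case $e_n-\theta e_1\in\overline E$. By symmetry $w<0$ at exterior points with $x_1\ge0$, so $E\setminus\Omega\subset\{x_1\le0\}$. Hence $E$ is contained in $\{x_1+\theta x_n\le0\}$ and misses a part of it of positive measure. This contradicts (N2).
\end{proof}

\begin{lemma}\label{lem:clear}
There exists $c>0$ with the following property. If $E$ is a Neumann solution in an $R$-regular set $\Omega$, $x_0\in\partial\Omega$, $r\le cR$ and $|E\cap\Omega\cap B_r(x_0)|\le cr^n$, then $\overline E\cap B_{cr}(x_0)=\varnothing$.
\end{lemma}

\begin{proof}
Normalise $x_0=0$ and $r=1$. It suffices to show that $\overline E\cap\Omega\cap B_{1/2}=\varnothing$, because then $w\le-c'd^{-s}+C<0$ at exterior points close to the origin, and (N3) applies.

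Suppose that this fails for sets $E_k$, with $c=1/k$. By the density estimate in (N1),
\[
m_k\coloneqq\sup\{d(x):x\in\overline{E_k}\cap\Omega_k\cap B_{3/4}\}\to0.
\]
Start from $x\in\overline{E_k}\cap\Omega_k\cap B_{1/2}$. Whenever there is $y\in\overline{E_k}\cap\Omega_k$ with $|y-x|<d(x)/(8m_k)$ and $d(y)\ge2d(x)$, replace $x$ by $y$. The total displacement is less than $1/4$, so the process stops at a point $x_k$. Rescaling around $x_k$ by the factor $1/d(x_k)$, we obtain in the limit a nonempty solution in a half-space whose interior part lies in $\{d\le2\}$. This contradicts Lemma~\ref{lem:wedge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stick}]
Apply Lemma~\ref{lem:clear} to $E$ and to $E^c$.
\end{proof}

We also obtain a weak form of orthogonality.

\begin{corollary}\label{cor:touch}
Let $E$ be a Neumann solution and $\psi\in C^1(\R^n)$. If $\psi|_{\overline E}$ has a local maximum at $x_0\in\overline E\cap\partial\Omega$, then the inner normal derivative of $\psi$ at $x_0$ is nonpositive.
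\end{corollary}

\begin{proof}
Otherwise any blow-up at $x_0$ is empty in the limit half-space, by Lemma~\ref{lem:wedge}. This contradicts Lemma~\ref{lem:clear}.
\end{proof}

\section{The linearised problem and proof of Theorem~\ref{thm:flat}}\label{sec:flat}

We shall use the interior regularity theorem in the following form.

\begin{theorem}[{\cite[Theorem 6.1]{CRS10} and \cite{BFV14}}]\label{thm:int}
There exists $\eps_1>0$ such that, if $E$ satisfies {\rm(N1)} and {\rm(N2)} in $B_1$ and $\{x_1<-\eps_1\}\subset E\subset\{x_1<\eps_1\}$ in $B_1$, then $\partial E\cap B_{1/2}$ is a smooth graph in the direction $e_1$, with $C^2$ norm at most $C$. Here $\eps_1$ and $C$ depend only on $n$, $s$ and $M$.
\end{theorem}

These papers state their results for minimisers, but use minimality only through the density estimates and the viscosity inequalities. See~\cite{CFS23} for their use in min-max theory, and~\cite{WW26} for stationary sets.

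We write $x=(t,x')$ and $x'=(x'',x_n)\in\R^{n-2}\times\R$. Let $Q'$ be the set of pairs $(x',y')$ with $\max\{x_n,y_n\}>0$, and define
\[
\LL\xi(x')\coloneqq\pv\int_{\{y':\,(x',y')\in Q'\}}\frac{\xi(x')-\xi(y')}{|x'-y'|^{n+s}}\,dy'.
\]
For $n=2$ we call this operator $\LL_1$. If $\xi\in C_c^\infty(\R^{n-1})$, then $\LL\xi=O(|x_n|^{-s})$ locally and $\LL\xi=O(|x'|^{-n-s})$ at infinity. We say that $\LL h=q$ \emph{weakly} if $\int h\LL\xi=\int q\xi$ for all such $\xi$; the support of $\xi$ may cross $\{x_n=0\}$. From now on,
\[
\alpha\coloneqq\frac s{2n+4}.
\]

The symbol in the next proof and the location of its zeros are due to~\cite{DRVW25}. We include the argument because our solutions are not known to have finite energy.

\begin{lemma}\label{lem:1D}
Let $|v(y)|\le(1+|y|)^{1+\alpha}$ and $\LL_1v=q$ weakly, with $q\in L^\infty_{\rm loc}(\R)$ and $|q|\le1$ in $(-4,4)$. Then $|v(y)-v_0|\le C|y|^{1+s/2}$ in $(-1,1)$, for some $v_0\in\R$.
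\end{lemma}

\begin{proof}
Multiply $v$ by a cut-off supported in $(-3,3)$ and equal to $1$ in $[-2,2]$. By interior regularity for the fractional Laplacian, $v$ is $C^1$ in $(0,4)$. So we may assume that $v$ has compact support and $|q|\le C(1+|y|)^{-2-s}$. Test functions converging to $1$ then give $\int q=0$. Set
\[
\hat v_\pm(\beta)\coloneqq\int_0^\infty v(\pm y)y^{-\beta-1}dy,\qquad \hat q_\pm(\beta)\coloneqq(1+s)\int_0^\infty q(\pm y)y^{s-\beta}dy,
\]
\[
B(\beta)\coloneqq\frac{\Gamma(1+\beta)\Gamma(1+s-\beta)}{\Gamma(1+s)},\qquad A(\beta)\coloneqq\frac{\cos(\pi(\beta-s/2))}{\cos(\pi s/2)}.
\]
For $-1<\operatorname{Re}\beta<0$, a dyadic decomposition shows that $y_\pm^{s-\beta}$ are admissible test functions. The formulas for the fractional Laplacian of powers (see~\cite{DRVW25}) give $\hat q_+=B(A\hat v_+-\hat v_-)$ and $\hat q_-=\hat v_--B\hat v_+$. Thus
\begin{equation}\label{mellin}
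\hat v_+=\frac{\hat q_++B\hat q_-}{B(A-B)}.
\end{equation}

Consider the strip $|\operatorname{Re}\beta-s/2|\le1$. There $\hat q_\pm$ and $B$ are holomorphic and bounded, and $B\neq0$. At infinity, $B/A\to0$ and $|AB|\asymp|\beta|^{1+s}$. For $\beta=1+s/2+i\xi$ we have $A<0$ and
\[
B=\beta(\beta-1)\,|\Gamma(s/2+i\xi)|^2/\Gamma(1+s),
\]
so $B/A$ is never a positive real number. The same holds on the other edge, by the symmetry $\beta\mapsto s-\beta$. By the argument principle, $1-B/A$ has as many zeros as poles in the strip, namely two. They are $\beta=0$ and $\beta=s$. At $\beta=s$ the numerator in~\eqref{mellin} is $(1+s)\int q=0$.

We now move the line of Mellin inversion from $\operatorname{Re}\beta=-1/2$ to $\operatorname{Re}\beta=1+s/2$. Only the pole at $0$ contributes, which proves the claim for $y>0$. For $y<0$ it follows from the equation, which reads
\[
v(y)=(1+s)|y|^{1+s}\Big(q(y)+\int_0^\infty v(z)(z-y)^{-2-s}dz\Big).\qedhere
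\]
\end{proof}

\begin{lemma}\label{lem:liou}
If $|h(x')|\le C(1+|x'|)^{1+\alpha}$ and $\LL h=0$ weakly, then $h(x')=a+b\cdot x''$.
\end{lemma}

\begin{proof}
Let $\varrho$ be a real Schwartz function on $\R^{n-2}$ and let $v\coloneqq h*\varrho$, the convolution being in $x''$. The derivatives of $v$ in $x''$ have the same growth as $h$. Testing with products, we see that $\LL_1v(x'',\cdot)$ is an integral of second differences of $v$ in $x''$ against the kernel, and hence is locally bounded. By Lemma~\ref{lem:1D}, $v$ is continuous and $\partial_nv=0$ on $\{x_n=0\}$. Off this hyperplane, $v$ is a smooth solution.

We claim that $v=0$ if $\hat\varrho$ vanishes near the origin. In that case $\nu*v=0$ for some Schwartz probability density $\nu$. Let $\sigma\coloneqq1+s/2$ and $\psi\coloneqq(1+|x''|^2)^{\sigma/2}+\phi(x_n)$. Here $\phi\ge0$ is smooth, $\phi'(0)<0$, $\phi(y)=y^\sigma$ for $y\ge1$, and $\phi(y)=C_1|y|^\sigma$ for $y\le-1$. If $C_1$ is chosen large after fixing $\phi$ on $[0,\infty)$, then $\LL\psi>0$ for $x_n\le-1$. Also $\LL\psi\ge-C$ for all $x_n\ne0$: as $x_n\nearrow0$, the only unbounded term is a positive multiple of $-\phi'(0)|x_n|^{-s}$.

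Suppose that $v-\eps\psi$ has a positive maximum $m$, attained at $x'$. Since $\phi'(0)<0$, we have $x_n\ne0$. Since $\LL(v-\eps\psi)(x')\ge0$, we have $x_n>-1$. Therefore
\[
C\eps\ge\LL(v-\eps\psi)(x')\ge c\int_{\{1<y_n-x_n<2\}}(m-v+\eps\psi)(y')\,\nu(x''-y'')\,dy'\ge cm.
\]
Letting $\eps\to0$ gives $v\le0$. Likewise $v\ge0$, and the claim follows.

So, for almost every $x_n$, the Fourier transform of $h(\cdot,x_n)$ is supported at the origin, and $h=a(x_n)+b(x_n)\cdot x''$ by the growth bound. The coefficients solve $\LL_1a=0$ and $\LL_1b=0$; if $n=2$ the proof starts here. Lemma~\ref{lem:1D}, applied to $R^{-1-\alpha}a(R\,\cdot)$ with $R\to\infty$, shows that $a$ is constant, because $\alpha<s/2$. The same holds for $b$.
\end{proof}

For $x_0\in\partial\Omega$, let $\operatorname{fl}(x_0,r)$ be the least $a\ge0$ such that
\begin{equation}\label{flat}
\{(x-x_0)\cdot e<-a\}\subset E\subset\{(x-x_0)\cdot e<a\}\qquad\text{in }B_r(x_0)
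\end{equation}
for some unit vector $e$ \emph{tangent} to $\partial\Omega$ at $x_0$. The iteration below is that of~\cite{CRS10}. In the interior, a weak equation for integrated heights is also used in~\cite{WW26}.

\begin{lemma}\label{lem:impr}
There exists $k_0=k_0(n,s,M)$ with the following property. Let $E$ be a Neumann solution in a $1$-regular set $\Omega$, let $0\in\partial E\cap\partial\Omega$ and $k\ge k_0$. If $\operatorname{fl}(0,2^{-j})\le2^{-j(1+\alpha)}$ for all $j\le k$, then this holds also for $j=k+1$.
\end{lemma}

\begin{proof}
Take counterexamples with $k\to\infty$, dilate them by $2^k$, and omit the index $k$ from $E$ and $\Omega$. Put $\eps\coloneqq2^{-k\alpha}$ and $\delta\coloneqq2^{-k}=\eps^{1/\alpha}$, so that $\Omega$ is $1/\delta$-regular. The directions at two consecutive scales differ by $O(2^{-j\alpha})$. Hence we may assume that $e_n$ is the inner normal at $0$ and that
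\begin{equation}\label{supp}
v\coloneqq u+\sign t\quad\text{vanishes outside}\quad\{|t|\le C\eps(1+|x|)^{1+\alpha}\}.
\end{equation}
Along a subsequence, $h_k(x')\coloneqq\frac1{2\eps}\int_{-1}^1v(t,x')\,dt$ converges weakly-$*$ in $L^\infty_{\rm loc}$ to a function $h$ with $|h|\le C(1+|x'|)^{1+\alpha}$.

To replace $\Omega$ by $\{x_n>0\}$ we shall use the radius $R\coloneqq\eps^{-2/s}$. In $B_R$ these two sets differ only in the layer $\{|x_n|\le\delta R^2\}$, and our choice of $\alpha$ gives
\begin{equation}\label{layer}
\delta R^{n+1}+R^{-s}\le2\eps^2.
\end{equation}

\smallskip\noindent\emph{Step 1: $\LL h=0$ weakly.} Fix $\xi\in C_c^\infty(\R^{n-1})$, and $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $X_0\coloneqq\xi(x')\chi(t)e_1$ and
\[
\mathcal D(x,y)\coloneqq\div_x\big(K(x-y)X_0(x)\big)+\div_y\big(K(x-y)X_0(y)\big).
\]
If $\bar d$ is the signed distance to $\partial\Omega$, the field $X_0-(X_0\cdot\nabla\bar d)\nabla\bar d$ is tangent and differs from $X_0$ by $O(\delta)$ in $C^1$. By criticality and Lemma~\ref{lem:energy}, $\iint_Q(1-u(x)u(y))\mathcal D=O(\delta)$.

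Let $\ell\coloneqq L\eps$, with $L$ large depending on $\xi$, and let $Z'$ be the set of pairs $(x',y')$ for which $|x_n|$, $|y_n|$ and $|x'-y'|$ are all less than $\ell$. We claim that
\begin{equation}\label{weak}
\iint_{\{(x',y')\in Q'\setminus Z'\}}\big(1-u(x)u(y)\big)\mathcal D(x,y)\,dx\,dy=o(\eps).
\end{equation}
Consider first the pairs in $Q$ with $(x',y')\in Z'$ and, say, $x\in\operatorname{spt}X_0$. The points $x$ with $|t|\le2\ell$ are covered by $C\ell^{2-n}$ balls of radius $\ell$, and contribute $O(\ell^{2-s})$ by Lemma~\ref{lem:energy}. If $|t|>2\ell$, then $u(x)\ne u(y)$ forces $|t-y_1|\ge|t|/2$, and the contribution is at most $C\ell^n\int_{2\ell}^2t^{1-n-s}dt=O(\ell^{2-s})$. Among the remaining pairs, those in $B_R$ that are affected by the change from $Q$ to $Q'$ have one point in the layer and satisfy $|x-y|\ge\ell/2$. By~\eqref{layer}, this change costs $O(\eps^{2-s})$. This proves~\eqref{weak}.

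For a fixed large $\rho$, we now set $v$ equal to zero outside $\{|x'|<\rho,\ |t|<1\}$, and modify $u$ and $h_k$ accordingly. By~\eqref{supp}, this changes~\eqref{weak} by $O(\eps\rho^{\alpha-s})$. The distribution $\mu_{x'}\coloneqq-\frac12\partial_tu(\cdot,x')$ has mass $1$ and first moment $\eps h_k(x')$. Integrating by parts, we find that the integral of $(1-u(x)u(y))\mathcal D$ in $(t,y_1)$ equals $4(\xi(x')-\xi(y'))\Gamma$, where
\[
\Gamma\coloneqq\Big\langle\mu_{x'}\otimes\mu_{y'},\int_0^{t-y_1}K(\tau,x'-y')\,d\tau\Big\rangle.
\]
If $\mu_{x'}$ and $\mu_{y'}$ are supported in a common interval of length $\sigma$, Taylor's formula and $|u|\le1$ give
\begin{equation}\label{taylor}
\Gamma=\eps\,\frac{h_k(x')-h_k(y')}{|x'-y'|^{n+s}}+O\Big(\frac{\sigma^3}{|x'-y'|^{n+s+2}}\Big).
\end{equation}

Let $D\coloneqq\max\{x_n,y_n\}$. If $|x'-y'|\ge D/8$, then also $|x'-y'|\ge\ell/16$. Taking $\sigma=C\eps$, the total error from these pairs is at most $C\eps^3\int_0^\infty(D+\ell)^{-2-s}dD=o(\eps)$. If $|x'-y'|<D/8$, then $D\ge\ell$, and Theorem~\ref{thm:int} applies at scale $D/2$. Thus $\partial E$ is there a graph of height $O(\eps)$ and curvature $O(1/D)$, so we can take $\sigma=C(\eps/D)^{1/2}|x'-y'|$. The total error from these pairs is at most $C\int_\ell^C(\eps/D)^{3/2}D^{1-s}dD=o(\eps)$.

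Finally, we symmetrise the main term of~\eqref{taylor}. Removing $Z'$ changes $\LL\xi$ by $O(\ell^{1-s})$ in $L^1$, so we obtain $\int_{\{|x'|<\rho\}}h_k\LL\xi=O(\rho^{\alpha-s})+o(1)$. We conclude by letting $k\to\infty$ and then $\rho\to\infty$.

\smallskip\noindent\emph{Step 2: uniform convergence.} By Lemma~\ref{lem:liou}, $h=a+b\cdot x''$. We claim that $t/\eps-h(x')\le o(1)$ on $\overline E\cap B_1$. Suppose instead that this quantity exceeds some $\theta>0$ along a subsequence, and maximise
\[
\psi(x)\coloneqq t/\eps-h(x')-A(|x'|^2-1)_+^3+\theta x_n/8
\]
over $\overline E\cap\overline{B_3}$. For $A$ large and fixed, the maximum point $y$ satisfies $|y'|<2$ and $m\coloneqq y_1/\eps-h(y')\in[\theta/2,C]$. For small $\rho$, independent of $k$, we have $\nabla\psi\cdot\nabla\bar d\ge\theta/16$ in $B_3\cap\{d<\rho\}$, where $\bar d$ is positive in $\Omega$. So $y\notin\partial\Omega$, by Corollary~\ref{cor:touch}. By (N2) and (N3),
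\begin{equation}\label{sign}
\pv\int_Uu(z)K(y-z)\,dz\ge0,
\end{equation}
where $U\coloneqq\R^n$ if $y\in\Omega$, and $U\coloneqq\Omega$ otherwise.

In $B_\rho(y)$, the set $E$ lies below the level surface of $\psi$ through $y$, whose curvature is $O(\eps)$. Hence the part of~\eqref{sign} coming from $B_\rho(y)$ is at most $C\eps\rho^{1-s}$ plus the same integral for the tangent half-space. The latter vanishes if $y\in\Omega$ or $d(y)\ge\rho$. Otherwise, replace $\Omega$ by its tangent half-space at the point closest to $y$, at a cost $O(\delta)$. The resulting integral is nonpositive by symmetry, since $\nabla\psi(y)\cdot\nabla\bar d(y)>0$.

Outside $B_\rho(y)$, compare $E$ with the half-space $\{t<\eps(h+m)\}$. By symmetry and~\eqref{layer}, this half-space contributes $o(\eps)$. By~\eqref{supp} and the weak convergence of $h_k$, the difference contributes at most
\[
-2m\eps\int_{\{z_n>0,\ |z'-y'|>\rho\}}\frac{dz'}{|z'-y'|^{n+s}}+o(\eps)\le-c\theta\eps+o(\eps),
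\]
with $c$ independent of $\rho$. For small $\rho$ this contradicts~\eqref{sign}, proving the claim.

The same argument applies to $E^c$. As $0\in\partial E$, we get $a=0$. Thus $\operatorname{fl}(0,1/2)=o(\eps)$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
As $\eps_0\to0$, the sets $\overline E$ and $\overline{E^c}$ converge locally in $\R^n$, in the Hausdorff sense, to $\{x_1\le0\}$ and $\{x_1\ge0\}$. This follows from (N1) inside $\Omega$, from (N3) outside, and from Lemma~\ref{lem:clear} near $\partial\Omega$. So the hypothesis of Lemma~\ref{lem:impr} holds, with $k$ as large as we wish, at every contact point $x_0\in\partial E\cap\partial\Omega\cap B_{10}$. We iterate it and put $\beta\coloneqq\alpha/2$. Given $\eta>0$, if $\eps_0$ is small we find tangent unit vectors $e(x_0)$, with $|e(x_0)-e_1|\le\eta$, such that
\begin{equation}\label{decay}
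\text{\eqref{flat} holds with $e=e(x_0)$ and $a=\eta\min\{r,r^{1+\beta}\}$, for all $r\le1/\eta$.}
\end{equation}
In particular, $e(\cdot)$ is $\beta$-H\"older continuous.

Let $x\in\partial E\cap B_2$ with $d=d(x)>0$, and let $x_0$ be a closest contact point. Then $|x-x_0|\le Cd$. Otherwise, by~\eqref{decay}, moving along $\partial\Omega$ from the projection of $x$ by $|x-x_0|/4$ in the directions $\pm e(x_0)$ we would reach both phases, and so find a closer contact point.

It follows that $\partial E\cap B_{d/4}(x)$ is a smooth graph over $x_0+e(x_0)^\perp$, with height at most $C\eta d^{1+\beta}$ and curvature at most $C/d$. If $x\in\Omega$, this is Theorem~\ref{thm:int}. Otherwise it follows from the implicit function theorem: $d^sw(x_0+d\,\cdot)$ is $C^2$-close to the potential of a half-space orthogonal to a flat wall, whose derivative along $e(x_0)$ is negative. By interpolation, the normal at $x$ differs from $e(x_0)$ by at most $C\eta^{1/2}d^{\beta/2}$.

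Together with~\eqref{decay}, this shows that all chords of $\partial E\cap B_2$ are almost orthogonal to $e_1$, so $\partial E$ is a differentiable graph. To compare the normals at $x$ and $y$, we use the curvature bound if $|x-y|\le cd^{1+\beta/2}$, and the closest contact points otherwise. This gives H\"older continuity with exponent $\gamma\coloneqq\beta/(2+\beta)$. At a contact point the normal is $e(x_0)$, which is tangent to $\partial\Omega$.
\end{proof}

\section{A boundary inequality and proof of Theorem~\ref{thm:bern}}\label{sec:bern}

In this section $n=2$, so that $K(z,\tau)=(z^2+\tau^2)^{-1-s/2}$. We set
\[
G(z,\tau)\coloneqq\int_0^\tau K(z,\sigma)\,d\sigma,\qquad\G(z,\tau)\coloneqq\int_0^\tau G(z,\sigma)\,d\sigma,\qquad g\coloneqq G(1,\cdot).
\]
For the subgraph of $f$, equations~\eqref{EL1} and~\eqref{EL2} become
\begin{equation}\label{graph}
H[f](y)\coloneqq\pv\int_{\{y':\,(y,y')\in Q'\}}G\big(y-y',f(y)-f(y')\big)\,dy'=0\qquad\text{for }y\ne0.
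\end{equation}

Let $\phi$ be a Lipschitz function on $[0,\infty)$ with $\phi(0)=0$. For $z>0$ define
\[
W(z,\tau)\coloneqq\int_0^\infty G\big(z+y,\tau-\phi(y)\big)\,dy.
\]
This function is strictly increasing in $\tau$, and has the sign of $\tau$ when $|\tau|\ge Cz$. Let $F(z)$ be its zero and $\kappa(z)\coloneqq W_\tau(z,F(z))$. Thus $\phi(-z)\coloneqq F(z)$ is the only extension of $\phi$ that solves~\eqref{graph} for $y<0$. Scaling and the implicit function theorem give
\begin{equation}\label{Fbounds}
|F|/z+|F'|+z|F''|\le C\qquad\text{and}\qquad c\le z^{1+s}\kappa\le\frac1{1+s}.
\end{equation}
Integrating by parts in $W_z$, we also find
\begin{equation}\label{Fprime}
\kappa F'=G(z,F)-\int_0^\infty\phi'(y)K\big(z+y,F-\phi(y)\big)\,dy.
\end{equation}

\begin{lemma}\label{lem:key}
If $\phi$ vanishes in a neighbourhood of $0$, then
\[
\mathcal B(\phi)\coloneqq\int_0^\infty\Big(\frac{G(z,F)^2}\kappa-F'\,G(z,F)\Big)dz\ge0.
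\]
\end{lemma}

\begin{proof}
We use the variables
\[
p=\tan\omega\coloneqq F/z,\qquad\dot p\coloneqq zp'=F'-p,\qquad k\coloneqq z^{1+s}\kappa,\qquad\lambda\coloneqq1+s/2.
\]
If $\phi=0$ on $[0,a]$, then $W=\int_0^aG(z+y,\tau)\,dy+O(1)$. This and~\eqref{Fprime} show that $p$ and $\dot p$ are $O(z^s)$ as $z\to0$. They are bounded at infinity. So all the integrals below converge, and
\begin{equation}\label{null}
\int_0^\infty z^{-1-s}\big(\Phi'(p)\dot p-s\Phi(p)\big)\,dz=0
\end{equation}
for every continuous, piecewise $C^1$ function $\Phi$ with $\Phi(0)=0$ and $\Phi'(p)=O(|p|)$.

\smallskip\noindent\emph{Step 1: a differential inequality for $W$.} For $\tau>0$,
\[
\partial_\sigma\Big(\Delta G+\frac2\tau K\Big)(Y,\sigma)=\frac{2+s}{(Y^2+\sigma^2)^{2+s/2}}\Big(2+s-\frac{2\sigma}\tau\Big).
\]
So $\Delta G+\frac2\tau K$ is largest at $\sigma=\lambda\tau$, for every $Y$. Consequently, whatever $\phi$ is,
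\begin{equation}\label{pde}
\Delta W+\frac2\tau W_\tau\le\int_z^\infty\Big(\Delta G+\frac2\tau K\Big)(Y,\lambda\tau)\,dY\eqqcolon z^{-2-s}\,\Xi(\lambda\tau/z).
\end{equation}
The reverse inequality holds for $\tau<0$. To compute $\Xi$, let
\[
\kappa_0(q)\coloneqq\int_1^\infty K(Y,q)\,dY=\int_0^1x^sg'(qx)\,dx.
\]
Since $-G_z(1,q)=(1+s)g+qg'$ and $q\kappa_0'=g'-(1+s)\kappa_0$, we obtain
\begin{equation}\label{Xi}
\Xi=\Xi_0+\frac{\kappa_0}q,\qquad\text{where}\quad\Xi_0\coloneqq(1+s)g+\Big(q+\frac1q\Big)g'\quad\text{and}\quad\Xi_0'=-\frac{g'}{q^2}.
\end{equation}

Now let $\zeta=(z,\tau)$ and $\eta\coloneqq\tau^2/|\zeta|^2$. The field $\eta\nabla W+2\eta W\zeta/|\zeta|^2$ has divergence $\eta(\Delta W+\frac2\tau W_\tau)$. We integrate it between the axis $\{\tau=0\}$, where $\eta=0$, and the graph of $F$, where $W=0$ and $\nabla W=\kappa(-F',1)$. The flux through a vertical segment is $O(|p|^3z^{-s})$, which tends to zero at both ends. Hence~\eqref{pde} gives
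\begin{equation}\label{green}
\int_0^\infty z^{-1-s}k\sin^2\omega\,(1+F'^2)\,dz\le\int_0^\infty z^{-1-s}U(p)\,dz,\qquad U(p)\coloneqq\int_0^p\frac{q^2\,\Xi(\lambda q)}{1+q^2}\,dq.
\end{equation}

\smallskip\noindent\emph{Step 2: reduction to one variable.} Put $e\coloneqq g(p)-kp$ and
\[
\mathcal S\coloneqq\frac{e^2}k+\sin^2\omega\,(k\dot p^2-2e\dot p)\ge0.
\]
Expanding $F'=p+\dot p$, we have
\[
\frac{g^2}k-F'g+k\sin^2\omega\,(1+F'^2)=\mathcal S+pg+(2\sin^2\omega-1)g\dot p.
\]
Thus~\eqref{green} and~\eqref{null} yield
\begin{equation}\label{reduce}
\mathcal B\ge\int_0^\infty z^{-1-s}\big(\mathcal S+\mathcal R(p)\big)dz,\qquad\mathcal R(p)\coloneqq pg(p)-U(p)+s\int_0^p\frac{q^2-1}{q^2+1}\,g(q)\,dq.
\end{equation}
The function $\mathcal R$ is even and vanishes at $0$. By~\eqref{Xi}, for $p>0$,
\[
\mathcal R'(p)=(1-s)g\cos^2\omega+\sin^2\omega\,\big(\Xi_0(p)-\Xi(\lambda p)\big)=\frac p{1+p^2}\int_0^\lambda m(x)g'(px)\,dx,
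\]
where
\[
m(x)\coloneqq(1-s)\chi_{(0,1)}(x)+x^{-2}\chi_{(1,\lambda)}(x)-\lambda^{-2-s}x^s.
\]

Let $\mathcal M(x)\coloneqq\int_0^xm$, $C_s\coloneqq\lambda^{-2-s}/(1+s)$ and $\mu\coloneqq-\mathcal M(1)=C_s-1+s$. From $x^s\le1-s+sx$ we get $\mathcal M\ge-\mu x^2$ on $[0,1]$. On $[1,\lambda]$ the function $\mathcal M$ is concave, and $\mathcal M(\lambda)=s(1-s)/(1+s)\ge0$. Integrating by parts,
\begin{equation}\label{Rprime}
\mathcal R'(p)\ge\frac p{1+p^2}\int_0^\lambda\mathcal M(x)\,\frac{(2+s)p^2x}{(1+p^2x^2)^{2+s/2}}\,dx.
\end{equation}
We have $\mu\le0$ exactly when $(1-s^2)\lambda^{2+s}\ge1$. The left side is log-concave in $s$, equals $1$ at $s=0$, and exceeds $1.04$ at $s=3/4$. So, for $s\le3/4$, we have $\mathcal M\ge0$ and $\mathcal R\ge0$, and the lemma is proved.

\smallskip\noindent\emph{Step 3: the range $s>3/4$.} Here we must use $\mathcal S$ as well. In this range $C_s\le1/4$ and $|\partial_sC_s|\le2C_s$, so $\partial_s\mu\ge1/2$. Since $\mu=4/27$ at $s=1$, it follows that $\mu\le4s/27$, and therefore
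\[
\mathcal M(x)\ge-\tfrac{4s}{27}\min\{x^2,3-2x\}.
\]
The maxima of $y(1+y^2)^{-19/8}$ and $y^3(1+y^2)^{-19/8}$ are attained at $y^2=4/15$ and $y^2=12/7$, and are less than $0.3$ and $0.21$. So the last fraction in~\eqref{Rprime} is at most $\min\{0.9p,\,0.63/(px^2)\}$. The integral of $\min\{x^2,3-2x\}$ over $(0,3/2)$ is $7/12$, and it is at most $5/4$ with the weight $x^{-2}$. Hence
\begin{equation}\label{deficit}
\mathcal R'(p)\ge-s\sin^2\omega\,\frac{N(p)}p,\qquad N(p)\coloneqq\min\Big\{\frac p{12},\frac1{8p}\Big\}.
\end{equation}

Let $\Phi$ be the even function with $\Phi(0)=0$ and $\Phi'=2\varphi\sin^2\omega$ for $p>0$, where
\[
\varphi\coloneqq\Big(1-\frac4{7\cos\omega}\Big)(1-\sin\omega)\quad\text{if }p\le1,\qquad\varphi\coloneqq\frac{N(p)}{2p}\quad\text{if }p>1.
\]
By~\eqref{null} and~\eqref{reduce}, it suffices to prove that $(\mathcal S-\Phi'\dot p)+(\mathcal R+s\Phi)\ge0$. By symmetry we take $p>0$. Minimising in $\dot p$ gives
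\begin{equation}\label{Smin}
\mathcal S-\Phi'\dot p\ge\frac{e^2-(e+\varphi)^2\sin^2\omega}k.
\end{equation}
Note also that $g(p)=\int_0^\omega\cos^s\theta\,d\theta\ge\sin\omega$.

Let $p\le1$. Since $k\le4/7$ by~\eqref{Fbounds}, we have $e\ge\sin\omega-4p/7>0$. This gives $(e+\varphi)\sin\omega\le e$, so the right side of~\eqref{Smin} is nonnegative. By~\eqref{deficit}, $(\mathcal R+s\Phi)'\ge s\sin^2\omega\,(2\varphi-\frac1{12})$. The last factor decreases in $p$, is positive at $p=1$, and exceeds $1/7$ at $p=3/4$. So $\mathcal R+s\Phi\ge0$ on $[0,1]$, and its value at $1$ is at least
\[
\tfrac34\cdot\tfrac17\cdot\big(\tfrac34-\arctan\tfrac34\big)>\tfrac1{100}.
\]

Let $p>1$. By~\eqref{deficit}, we still have $\mathcal R+s\Phi\ge1/100$. The numerator in~\eqref{Smin} is at least $-\varphi^2p^2=-N^2/4$. It can be negative only if
\[
e<\varphi p^2\,\frac{1+\sin\omega}{\sin\omega}\le\frac{1+\sqrt2}{16},
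\]
and then $kp=g-e>1/2$. So the right side of~\eqref{Smin} is at least $-pN^2/2\ge-1/(16\sqrt{96})>-1/100$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bern}]
Assume that $f(0)=0$. For $a\in[0,1]$ let $f_a(y)\coloneqq f((y-a)_+)$ for $y\ge0$, and extend it by $f_a(-z)\coloneqq F_a(z)$ as above. Then $f_0=f$. Differentiating $W(z,F_a)=0$ in $a$ and using~\eqref{Fprime}, we get
\[
\partial_aF_a=-\frac1\kappa\int_0^\infty f_a'(y)K\big(z+y,F_a-f_a(y)\big)dy=F_a'-\frac{G(z,F_a)}\kappa.
\]
This is bounded, and it is $O(z^{1+s})$ as $z\to0$ when $a>0$. Define
\[
\mathcal W(a)\coloneqq\int_0^\infty\big(\G(z,F_a)-\G(z,F_0)\big)\,dz.
\]
The integrand is $O(\min\{z^{-s},az^{-1-s}\})$, so $\mathcal W(0^+)=0$. Also $\mathcal W'(a)=-\mathcal B(f_a)$. By Lemma~\ref{lem:key},
\begin{equation}\label{Wneg}
\mathcal W\le0.
\end{equation}

Write $D\phi\coloneqq\phi(y)-\phi(y')$, $G_\phi\coloneqq G(y-y',D\phi)$ and $\G_\phi\coloneqq\G(y-y',D\phi)$. Consider the renormalised energy
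\[
\mathcal E(a)\coloneqq\frac12\iint_{Q'}\big(\G_{f_a}-\G_f-G_f\,D(f_a-f)\big)\,dy\,dy'.
\]
We claim that $\mathcal E(1)=\int_0^1\mathcal W$. This will finish the proof. Indeed $\G$ is strictly convex in $\tau$, so~\eqref{Wneg} then forces $f_1-f$ to be constant. Hence $f(y)=f((y-1)_+)$ for $y\geq0$, and $f\equiv0$.

To prove the claim, let $\varrho(y)\coloneqq\min\{|y|,|y-a|\}$. The bounds on $f'$ and $f''$ give, on $Q'$,
\[
|D\partial_af_a|\le C\min\Big\{1,\frac{|y-y'|}{\varrho(y)}\Big\},\qquad|G_{f_a}-G_f|\le\frac C{|y-y'|^{2+s}}\min\Big\{1,\frac{|y-y'|}{1+|y|}\Big\}.
\]
The product is integrable, uniformly in $a$. So $\mathcal E$ is absolutely continuous, with derivative $\frac12\iint_{Q'}(G_{f_a}-G_f)D\partial_af_a$. We multiply $\partial_af_a$ by a cut-off at a large scale, which preserves the bound above, and symmetrise. Since $H[f]=0$, $H[f_a]=0$ for $y<0$, and $\partial_af_a=0$ on $(0,a)$, we find
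\[
\mathcal E'(a)=-\int_a^\infty f_a'\,H[f_a]\,dy=-\iint_{\{y'<a<y\}}f_a'(y)\,(G_{f_a}-G_{\tilde f})\,dy\,dy'.
\]
Here $\tilde f\coloneqq f(\cdot-a)$, which solves the problem in $(a,\infty)$ and agrees with $f_a$ there. The last integral converges absolutely, because $f_a-\tilde f$ is bounded.

We insert a cut-off $\chi_R(y')$ at scale $R$ and use the identity
\[
\phi'(y)G_\phi=\phi'(y')G_\phi+(\partial_y+\partial_{y'})\G_\phi.
\]
Since $\G_{f_a}-\G_{\tilde f}=O(|y-y'|^{-1-s})$, and this difference vanishes for $y'=a$, the derivative terms give
\[
\int_{-\infty}^a\chi_R\,(\G_{\tilde f}-\G_{f_a})(a,y')\,dy'+O(R^{-s}).
\]
The term $\tilde f'(y')G_{\tilde f}$ integrates to zero, by the exterior equation for $\tilde f$. By the exterior equation for $f_a$, which vanishes on $[0,a]$, the term $f_a'(y')G_{f_a}$ gives
\[
\iint_{\{y'<0<y<a\}}\chi_R\,(\partial_y+\partial_{y'})\G_{f_a}=\int_{-\infty}^0\chi_R\,\big(\G_{f_a}(a,y')-\G_{f_a}(0,y')\big)dy'+O(R^{-s}).
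\]
The sum of these contributions is
\[
\int_{-\infty}^a\chi_R\,\G_{\tilde f}(a,y')\,dy'-\int_{-\infty}^0\chi_R\,\G_{f_a}(0,y')\,dy'+O(R^{-s}),
\]
which tends to $-\mathcal W(a)$ as $R\to\infty$. Thus $\mathcal E'=\mathcal W$, as claimed.
\end{proof}

\section{The min-max construction and proof of Theorem~\ref{thm:main}(i)--(ii)}\label{sec:minmax}

From now on $\Omega$ and $\p$ are as in Theorem~\ref{thm:main}. We approximate the perimeter by a mean field energy of Kac type, whose critical points satisfy a version of (N3) exactly. Let
\[
K_\eps(z)\coloneqq(|z|^2+\eps^2)^{-\frac{n+s}2},\qquad Tu(x)\coloneqq\int_{\{y:\,(x,y)\in Q\}}u(y)K_\eps(x-y)\,dy,\qquad\kappa_\eps\coloneqq T1.
\]
The function $\kappa_\eps$ is integrable and equals $c\eps^{-s}$ in $\Omega$. For small $\vartheta>0$, put $b\coloneqq\tanh(1/\vartheta)$ and
\[
V(t)\coloneqq\frac{1-t^2}4+\frac\vartheta2\int_0^t\operatorname{artanh}\sigma\,d\sigma\qquad\text{for }|t|\le b.
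\]
Extend $V$ to a smooth, even, coercive function with $V'>0$ on $[b,\infty)$, and define
\[
\F(u)\coloneqq\frac18\iint_Q\big(u(x)-u(y)\big)^2K_\eps(x-y)\,dx\,dy+\int_{\R^n}V(u)\kappa_\eps\,dx.
\]
For $|u|\le b$, the Euler--Lagrange equation and the second variation are
\begin{equation}\label{kac}
u=\tanh\frac{Tu}{\vartheta\kappa_\eps}\qquad\text{and}\qquad\F''(\xi)=\frac\vartheta2\int\frac{\xi^2\kappa_\eps}{1-u^2}-\frac12\int\xi\,T\xi.
\end{equation}
Solutions are smooth up to $\partial\Omega$ on each side. The energy bounds below follow the argument of Gromov and Guth, see~\cite{Gut09,CFS23}.

\begin{lemma}\label{lem:minmax}
For every small $\eps$ there exist $\vartheta$ and a solution $u_\eps$ of~\eqref{kac} such that $\F''$ has index at most $\p$ on $L^\infty(\R^n)$,
\begin{equation}\label{width}
C^{-1}\p^{s/n}\le\F(u_\eps)\le C\p^{s/n}
\end{equation}
with $C=C(\Omega,s)$, and
\begin{equation}\label{pure}
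\int\big(1-|u_\eps|+V(u_\eps)\big)\kappa_\eps\le\eps^{n+2},\qquad T(1-|u_\eps|)\le\eps\quad\text{in }\Omega.
\end{equation}
\end{lemma}

\begin{proof}
Take increasing finite partitions of $\R^n$ that generate the Borel sets. Let $\Pi_j$ be the orthogonal projections in $L^2(\kappa_\eps dx)$ onto the corresponding spaces $Y_j$ of step functions. Let $c_j$ be the infimum of $\max\F\circ\Gamma$ over all odd continuous maps $\Gamma\colon\mathbb S^{\p}\to Y_j$.

Choose $\p$ disjoint balls $B^i\subset\Omega$ of radius $r=c\p^{-1/n}$, and let $\eps\le r$. By the Borsuk--Ulam theorem, some $u$ in the image of $\Gamma$ has zero mean on each ball. Hence
\[
\F(u)\ge cr^{-s}\sum_i\int_{B^i}\big(u^2+V(u)\big)\ge c\p r^{n-s}=c\p^{s/n}.
\]
For the upper bound, let $P$ range over the unit sphere of a $(\p+1)$-dimensional space of polynomials of degree at most $D\le C\p^{1/n}$. On each line $P$ changes sign at most $D$ times, so
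\[
\int_\Omega|\sign P(x+z)-\sign P(x)|\,dx\le C\min\{1,D|z|\}.
\]
The map $\Gamma(P)\coloneqq b\,\Pi_j\sign P$ then shows that $c_j\le CD^s$, for small $\vartheta$ and large $j$.

For small $\eps$ we have $c_j<\F(0)=\frac14\int\kappa_\eps$. The min-max theorem for even functions, with its index estimate (\cite{LS88}, \cite[Chapter~10]{Gho93}), gives a critical point $u_j$ of $\F|_{Y_j}$ at level $c_j$ with index at most $\p$. By the maximum principle $|u_j|\le b$, so $u_j=\tanh(\vartheta^{-1}\Pi_j(Tu_j/\kappa_\eps))$. The operator $T/\kappa_\eps$ has a bounded kernel with respect to the finite measure $\kappa_\eps dx$, and is therefore compact. So a subsequence of $u_j$ converges in $L^2(\kappa_\eps dx)$ to a solution of~\eqref{kac}, which inherits~\eqref{width} and the index bound.

Finally, let $\vartheta\to0$ with $\eps$ fixed, and let $\bar u$ be a weak limit of these solutions. Since $\F(u)\ge\frac14\int\kappa_\eps-\frac14\int uTu$, we have $\int\bar uT\bar u>0$, so $\bar u\chi_\Omega\not\equiv0$. The Fourier transform of $K_\eps$ is positive. Hence the analytic functions $K_\eps*\bar u$ and $K_\eps*(\bar u\chi_\Omega)$ are not identically zero, and $T\bar u\ne0$ almost everywhere. By~\eqref{kac}, the solutions converge to $\pm1$ almost everywhere. Thus~\eqref{pure} holds for a suitably small $\vartheta$.
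\end{proof}

We record three consequences. First, if $\xi_0,\dots,\xi_{\p}$ have supports at mutual distance at least $D$, then
\begin{equation}\label{almost}
\F''(\xi_i)\ge-\p D^{-n-s}\|\xi_i\|_{L^1}^2\qquad\text{for some }i.
\end{equation}
Otherwise $\F''$ would be negative definite on their span. This is the ``almost stability'' of~\cite{CFS23}. Second,
\begin{equation}\label{abs}
\F''(|\xi|)=\F''(\xi)-2\iint_Q\xi_+(x)\xi_-(y)K_\eps(x-y)\,dx\,dy.
\end{equation}
Third, if $X$ is tangent, then $\F''(X\cdot\nabla u_\eps)$ is the second derivative of $\F$ along the flow of $X$. After a change of variables it takes the form~\eqref{var}, with $\frac12(u_\eps(x)-u_\eps(y))^2$ in place of $1-u(x)u(y)$ and $K_\eps$ in place of $K$, plus a term coming from $V$. That term is $O(\eps^n)$, by~\eqref{pure} and the bound $|\nabla^j\kappa_\eps|\le C\eps^{-j}\kappa_\eps$, valid on each side of $\partial\Omega$.

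From here on, constants may depend on $\p$. For a set $A$, let
\[
\mathcal N(A)\coloneqq\frac1\eps\sup_{|z|\le\eps}\int_A|u_\eps(x+z)-u_\eps(x)|\,dx.
\]
This is subadditive, and $\mathcal N(B_r)\le\min\{Cr^n/\eps,\int_{B_{r+\eps}}|\nabla u_\eps|\}$. Also, for all $z$,
\begin{equation}\label{transl}
\int_{B_r}|u_\eps(x+z)-u_\eps(x)|\,dx\le(|z|+\eps)\,\mathcal N(B_{r+|z|}).
\end{equation}
The next proof adapts~\cite{CSV19,CFS23}.

\begin{lemma}\label{lem:BV}
If $r\ge\eps$ and $B_{2r}(x)\subset\Omega$, then $\mathcal N(B_r(x))\le Cr^{n-1}$.
\end{lemma}

\begin{proof}
Let $M_\eps<\infty$ be the best constant. Let $\rho\ge\eps$ and $B_{8\rho}(y)\subset\Omega$. Call $B_\rho(y)$ \emph{bad} if
\[
\int_{B_{2\rho}(y)}|\nabla u_\eps|>L(1+M_\eps)^{1/2}\rho^{n-1},
\]
with $L$ large. Take a standard cut-off $\eta$ between $B_{2\rho}(y)$ and $B_{3\rho}(y)$, and let $\xi\coloneqq\eta\,\partial_iu_\eps$, with $i$ chosen to maximise $\|\xi\|_{L^1}$. By~\eqref{transl} and the third remark above, $\F''(\xi)\le C(1+M_\eps)\rho^{n-2-s}$. Since $|\int\xi|\le C\rho^{n-1}$, in a bad ball both $\xi_\pm$ have integral at least $\|\xi\|_{L^1}/3$. Then~\eqref{abs} gives
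\begin{equation}\label{bad}
\F''(|\xi|)\le-c\rho^{-n-s}\|\xi\|_{L^1}^2.
\end{equation}
By~\eqref{almost}, the bad balls of radius $\rho$ are covered by $\p$ balls of radius $C\rho$.

Now cover $B_r(x)$ by $C\theta^{-n}$ balls of radius $\rho=\theta r$. We obtain
\[
r^{1-n}\mathcal N(B_r(x))\le C\theta^{-1}(1+M_\eps)^{1/2}+C\theta^{n-1}M_\eps,
\]
which is trivially true also when $\theta r<\eps$. Fixing $\theta$ small yields $M_\eps\le C$.
\end{proof}

\begin{lemma}\label{lem:limit}
Along a sequence $\eps\to0$, we have $u_\eps\to u=\chi_E-\chi_{E^c}$ in $L^1_{\rm loc}(\R^n)$, where $E$ is a Neumann solution in $\Omega$. Moreover, $\F(u_\eps)\to\Per_s(E;\Omega)$, and $\F''(X\cdot\nabla u_\eps)\to\delta^2_E[X]$ for every tangent field $X$.
\end{lemma}

\begin{proof}
Compactness in $\Omega$ follows from Lemma~\ref{lem:BV} and~\eqref{transl}, and $|u|=1$ by~\eqref{pure}. Outside, $u_\eps$ has the sign of $Tu_\eps$, and $Tu_\eps\to w$. So Lemma~\ref{lem:ucp} gives the convergence there, and (N3). For $\rho\ge\eps$, the proof of Lemma~\ref{lem:energy} applies to $(u_\eps(x)-u_\eps(y))^2K_\eps(x-y)$; the points with $d\le C\eps$ contribute $O(\eps^{1-s})$. Hence the energy and its first two variations converge. In particular, $E$ is critical. The perimeter bound in (N1) follows from~\eqref{transl}.

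We deduce the density estimate from the equation, in the spirit of~\cite{KT26}. Let $E_\eps\coloneqq\{u_\eps\ge0\}$ and $v\coloneqq\chi_{E_\eps}-\chi_{E_\eps^c}$. By~\eqref{kac} and~\eqref{pure},
\begin{equation}\label{thresh}
K_\eps*v\ge-\eps\qquad\text{on }E_\eps\cap\Omega.
\end{equation}
Let $x_0\in E_\eps$ and $B_r(x_0)\subset\Omega$, with $r\geq8L\eps$ and $L$ large. For $y\in B_{r/8}(x_0)$, let $x\in E_\eps$ be closest to $y$, and put $R\coloneqq\max\{|x-y|,L\eps\}$ and $\rho\coloneqq R/L$. Then
\[
-\eps\le K_\eps*v(x)\le\big(-c+CL^{-s}\big)\rho^{-s}+2\rho^{-n-s}|E_\eps\cap B_R(x)|.
\]
If $\rho=\eps$ this is immediate. Otherwise we treat $B_\rho(x)$ by~\eqref{ball}, which also holds for $K_\eps$. So $E_\eps$ fills a fixed fraction of $B_{2R}(y)$. By Vitali's covering lemma, $|E_\eps\cap B_r(x_0)|\ge cr^n$.

The same holds for $\{u_\eps\le0\}$. This gives (N1), and the local Hausdorff convergence in $\Omega$ of both phases. Then (N2) follows from~\eqref{thresh} and~\eqref{ball}, as in Lemma~\ref{lem:comp}.
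\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)--(ii)}]
Take the set $E$ of Lemma~\ref{lem:limit}. The energy bounds follow from~\eqref{width}. If $\delta_E^2$ were negative definite on a space of tangent fields of dimension $\p+1$, so would be $X\mapsto\F''(X\cdot\nabla u_\eps)$ for small $\eps$, against Lemma~\ref{lem:minmax}. Part (ii) follows from (N1), (N3), Lemma~\ref{lem:ucp} and Theorem~\ref{thm:stick}.
\end{proof}

\section{The singular set and proof of Theorem~\ref{thm:main}(iii)}\label{sec:sing}

Given a Neumann solution $E$ and a field $X$, consider the measure on $\Omega\times\Omega$
\[
dI_{E,X}\coloneqq K(x-y)\,d(X\cdot Du)_+(x)\,d(X\cdot Du)_-(y),
\]
and let $I_E(X)$ be its total mass. It measures the failure of monotonicity along $X$, as in~\cite{SV13,CSV19}. Its mass on open sets is lower semicontinuous under the convergences considered above. We call $E$ \emph{stable} if
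\[
I_E(X)\le\delta_E^2[X]\qquad\text{for all }X\in C_c^\infty(\Omega,\R^n).
\]
By Lemma~\ref{lem:energy}, this property is preserved under the limits of Lemma~\ref{lem:comp}.

\begin{lemma}\label{lem:stab}
Let $E$ be as in Lemma~\ref{lem:limit}. There is a set $Z$ with at most $\p$ points such that, for every $x_0\in(\partial E\cap\overline\Omega)\setminus Z$:
\begin{enumerate}[label=\rm(\alph*)]
\item every blow-up of $E$ at $x_0$ is stable;
\item $I_E(X)<\infty$ for all tangent fields $X$ supported in a suitable neighbourhood of $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the set of points $x_0$ for which there are no $r_0,\Lambda>0$ such that, along a subsequence,
\begin{equation}\label{loc}
\F''(\xi)\ge-\Lambda\|\xi\|_{L^1}^2\qquad\text{for all bounded }\xi\text{ supported in }B_{r_0}(x_0).
\end{equation}
By~\eqref{almost}, $Z$ has at most $\p$ points. Fix $x_0\notin Z$ and such a subsequence. By~\eqref{bad} and~\eqref{loc}, small balls near $x_0$ are not bad. That is, for $y$ near $x_0$,
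\begin{equation}\label{grad}
\int_{B_{2\rho}(y)}|\nabla u_\eps|\le C\rho^{n-1}\qquad\text{if }B_{8\rho}(y)\subset\Omega\text{ and }\eps\le\rho\le\rho_0.
\end{equation}
Also, by~\eqref{abs}, for tangent $X$ supported in $B_{r_0}(x_0)$,
\begin{equation}\label{Ibound}
2I_E(X)\le\delta_E^2[X]+\Lambda\limsup_{\eps\to0}\|X\cdot\nabla u_\eps\|_{L^1}^2.
\end{equation}

Let $X$ be compactly supported in the blow-up of $\Omega$, and apply~\eqref{Ibound} to $X_\rho\coloneqq X((\cdot-x_0)/\rho)$. The first two terms scale like $\rho^{n-2-s}$, while the last one is $O(\rho^{2n-2})$ by~\eqref{grad}. This proves (a).

For (b) we must bound $\|X\cdot\nabla u_\eps\|_{L^1(\R^n)}$ up to and beyond $\partial\Omega$. Exterior points do not interact with each other, so we make them interact with a fixed piece of interface inside $\Omega$. By Theorem~\ref{thm:stick} and (N1), a blow-up at $x_0$ contains both phases in the interior part of $B_1$. Hence there is a field $Y$, compactly supported there, such that $\xi^0\coloneqq Y_\rho\cdot\nabla u_\eps$ satisfies
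\[
c\rho^{n-1}\le\Big|\int\xi^0\Big|\le\|\xi^0\|_{L^1}\le C\rho^{n-1}
\]
for arbitrarily small $\rho$ and, given $\rho$, for all small $\eps$.

Suppose that $X$ is tangent and supported in $B_\rho(x_0)$, and that $\|X\cdot\nabla u_\eps\|_{L^1}\to\infty$ along a further subsequence. Let $\xi\coloneqq\xi^0+\tau_\eps X\cdot\nabla u_\eps$, where $\tau_\eps\to0$ is such that the second term has norm $L\rho^{n-1}$. Since $X$ is tangent, the integrals of that term over $\Omega$ and over $\Omega^c$ tend to zero. So, for $L$ large, both $\xi_\pm$ have integral at least $L\rho^{n-1}/3$ over $\R^n$, and one of them has integral at least $c\rho^{n-1}/2$ over $\Omega$. Moreover, $\F''(\xi)\to\delta_E^2[Y_\rho]\le C\rho^{n-2-s}$. Now~\eqref{abs} and~\eqref{loc} give
\[
cL\le C+4\Lambda L^2\rho^{n+s}.
\]
This is false if $L$ is chosen large and then $\rho$ small. Thus (b) follows from~\eqref{Ibound}.
\end{proof}

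We shall use the following elementary fact. If a function is monotone in every direction of a linear subspace, then the directions in which it is nonincreasing form a closed convex cone containing a half of that subspace. So it is invariant along a hyperplane of the subspace. In particular, a nontrivial set that is monotone in all directions of $\R^n$ is a half-space.

\begin{lemma}\label{lem:class}
Let $E$ be a stable Neumann solution in $\Omega=\{x_n>0\}$, with $0\in\partial E$. If $u|_\Omega$ is monotone in every direction orthogonal to $e_n$, then $E$ is a half-space orthogonal to $\partial\Omega$.
\end{lemma}

\begin{proof}
After a rotation, $u|_\Omega$ depends only on $(x_1,x_n)$ and is nonincreasing in $x_1$. By (N3) and Lemma~\ref{lem:ucp}, the same holds in $\R^n$. Let $\mathcal C$ be the class of stable Neumann solutions in $\Omega$, with constant $M$, that have these two properties. It is compact, and invariant under dilations and horizontal translations.

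\smallskip\noindent\emph{Members of $\mathcal C$ are smooth in $\Omega$.} A blow-up $E'$ at an interior point is stable in $\R^n$ and invariant in $x''$. Testing with $X=\eta(\cdot/R)e$, where $\eta$ is a cut-off, gives $I_{E'}(X)\le CR^{n-2-s}$. If $E'$ were not monotone in the direction $e$, the invariance would give $I_{E'}(X)\ge cR^{n-2}$. So $E'$ is a half-space, and Theorem~\ref{thm:int} applies. By compactness, the curvature is at most $C/x_n$, and normals converge along convergent sequences in $\mathcal C$.

\smallskip\noindent\emph{The first component $\nu_1$ of the normal never vanishes in $\Omega$.} Suppose that it vanishes at $x$. Then $e_1$ is tangent to the surface at $x$, and differentiating~\eqref{EL1} along the surface (see~\cite{CFMN18}) gives $\int K(x-y)\,d(\partial_1u)(y)=0$. Since $\partial_1u\le0$, the function $u$ depends only on the last variable.

Let $a\coloneqq x_n$. Up to a change of sign, $u$ agrees with $u_a(y)\coloneqq\sign(a-y_n)$ near $\{y_n=a\}$. By Lemma~\ref{lem:wedge}, $u\not\equiv u_a$. Since $(y_n-a)(u-u_a)\ge0$, we have $\sigma\coloneqq\partial_nK*(u-u_a)(x)>0$. Now displace the hyperplane $\{y_n=a\}$ alone, with normal speed $\eta(\cdot/R)$. The second variation is that of a half-space, which is $O(R^{n-2-s})$, minus $\sigma R^{n-1}\int\eta^2$. It is negative for large $R$, against stability.

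\smallskip
By compactness, $\nu_1\ge c>0$ on $\partial E\cap\Omega$, which is nonempty by Theorem~\ref{thm:stick}. Hence $E$ is the subgraph $\{x_1<f(x_n)\}$ in $\Omega$, with $|f'(y)|+y|f''(y)|\le C$. By (N3), outside $\Omega$ it is the subgraph of the extension considered in Section~\ref{sec:bern}. Integrating out $x''$, we see that $f$ solves~\eqref{graph}. By Theorem~\ref{thm:bern}, $f$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(iii)}]
Let $S$ be the set of points of $\partial E\cap\overline\Omega$ having no neighbourhood as in the statement. It is closed. By Theorems~\ref{thm:int} and~\ref{thm:flat}, a point is not in $S$ if some blow-up there is a half-space, orthogonal to the wall when the point lies on $\partial\Omega$.

Cover $(\partial E\cap\overline\Omega)\setminus Z$ by countably many neighbourhoods as in Lemma~\ref{lem:stab}(b). Choose countably many tangent fields $X$, each supported in one of them, whose values at each point of this set are dense in $\R^n$ (at interior points) or in the tangent space of $\partial\Omega$ (at boundary points). Each measure $I_{E,X}$ is finite and does not charge the diagonal. We claim that
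\begin{equation}\label{dens}
\lim_{r\to0}r^{2+s-n}\,I_{E,X}\big(B_r(x)\times B_r(x)\big)=0\qquad\text{for all these }X,
\end{equation}
at every $x$ if $n=2$, and at $\mathscr H^{n-2-s}$-almost every $x$ if $n\ge3$. The first case is clear. In the second, Vitali's covering lemma bounds the $\mathscr H^{n-2-s}$ measure of the set where the upper limit exceeds $\theta>0$ by
\[
C\theta^{-1}\lim_{\delta\to0}I_{E,X}(\{|x-y|<\delta\})=0.
\]

Let $x\in(\partial E\cap\overline\Omega)\setminus Z$ satisfy~\eqref{dens}. By lower semicontinuity, every blow-up at $x$ is monotone, inside the limit domain, in each of the directions $X(x)$. If $x\in\Omega$, it is therefore a half-space. If $x\in\partial\Omega$, it is a half-space orthogonal to the wall, by Theorem~\ref{thm:stick}, Lemma~\ref{lem:stab}(a) and Lemma~\ref{lem:class}. So $x\notin S$, and the proof is complete.
\end{proof}

\begin{remark}\label{rem:3}
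Inside $\Omega$ blow-ups are cones, by~\cite{MSW19}. Let $n=3$. At interior points outside $Z$ these cones are stable, and the argument above shows that their singular set is $\mathscr H^{1-s}$-negligible, hence contained in the vertex. Stable $s$-minimal cones in $\R^3$ that are smooth away from the vertex are half-spaces, for every $s$, by the recent preprint~\cite{Cones}. It follows that $S\cap\Omega$ has at most $\p$ points when $n=3$.
\end{remark}

\end{document}
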